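\documentclass[11pt]{amsart}
\usepackage{mathpazo}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\IG}{I\mathbb G}
\newcommand{\cH}{\mathcal H}
\newcommand{\sD}{\mathsf D}
\newcommand{\ext}{\bigwedge\nolimits}
\newcommand{\SF}[1]{\mathbb S_{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SP}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
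\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\title[Morita's classes of homology cylinders]{Hopf algebras and the vanishing of Morita's classes of homology cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Morita used his traces on the Johnson cokernel to define classes $\tilde t_{2k+1}$ in the second cohomology of the homology cobordism group of homology cylinders. He conjectured that they give rise to additive invariants of homology $3$-spheres. We disprove this conjecture: every $\tilde t_{2k+1}$ is rationally trivial, in every genus, already for topological cobordism. More generally, we determine all the characteristic classes built from the traces and the first Johnson homomorphism. Only the Miller--Morita--Mumford classes survive. The proof uses the action of $\Out(F_2)$ on the tensor square of a Hopf algebra of $p$-adic measures to show that the periods of the remaining classes are divisible by every prime.
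\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $\Sigma$ be a compact oriented surface of genus $g\geq 1$ with one boundary component, and let $V=H_1(\Sigma;\Q)$. The mapping class group $\Mod(g,1)$ is a subgroup of the group $\cH$ of smooth homology cobordism classes of homology cylinders over $\Sigma$ \cite{GL,Le}. Both groups have a Johnson filtration, and the associated graded Lie algebras map to the Lie algebra $\sD^+=\bigoplus_{s\geq1}\sD_s$ of positive degree symplectic derivations of the free Lie algebra on $V$. For $\cH$ this map is rationally onto \cite{GL}. So the Johnson cokernel, studied through trace maps in \cite{Mo93,ES,CKV,C,CK}, measures the difference between the two groups. Its stable decomposition into $\SP$-modules is now known \cite{KRW,NW}. Much less is known about what it contributes to the cohomology of $\cH$.

The first invariants of the cokernel were Morita's traces $\Tr_{2k+1}\colon \sD_{2k+1}\to\Sym^{2k+1}(V)$. Together with the projection to $\sD_1=\ext^3V$, they map $\sD^+$ to the abelian Lie algebra
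$$
\mathfrak a=\ext^3V\oplus\bigoplus_{k\geq1}\Sym^{2k+1}(V).
$$
In \cite{Mo08}, Morita lifted this map to a representation of $\cH$ and obtained a characteristic map
$$
\rho^*\colon H^*(\mathfrak a)^{\SP}\longrightarrow H^*(\cH;\Q).
$$
The invariant pairing on $\Sym^{2k+1}(V)$ gives a class $t_{2k+1}\in H^2(\mathfrak a)^{\SP}$, and one puts $\tilde t_{2k+1}=\rho^*t_{2k+1}$. Under Kontsevich's theorem \cite{Ko}, the pullback of $t_{2k+1}$ to $\sD^+$ corresponds stably to the Morita class in $H_{4k}(\Out(F_{2k+2});\Q)$. This is known to be nonzero for $k=1,2,3$ \cite{Mo99,CV,Gr}.

The homology cobordism group $\Theta^3$ of homology $3$-spheres is central in $\cH$. The map $\rho^*$ is also defined for $\overline\cH=\cH/\Theta^3$ and for the group $\cH^{top}$ of topological cobordism classes. Morita conjectured that $\tilde t_{2k+1}$ is nonzero on these quotients and becomes zero on $\cH$ (see \cite{Mo08,MSS}). It would then be the transgression of a nonzero homomorphism $\Theta^3\to\Q$, one for each $k$. We show that this does not happen.

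\begin{theorem}\label{thm:main}
For all $g\geq1$ and $k\geq1$, the class $\tilde t_{2k+1}$ is zero in $H^2(\cH^{top};\Q)$, in $H^2(\overline\cH;\Q)$ and in $H^2(\cH;\Q)$.
\end{theorem}

The same method determines $\rho^*$ completely.

\begin{theorem}\label{thm:all}
For each of the three groups and all $g\geq 1$, the map $\rho^*$ kills every invariant form which has positive degree in the traces $\Tr_3,\Tr_5,\dots$. Its image is generated by classes $\hat e_i$ of degree $2i$, $i\geq1$, which restrict to the Miller--Morita--Mumford classes of $\Mod(g,1)$. For $g$ large compared to the degree, the image agrees with the polynomial algebra $\Q[\hat e_1,\hat e_2,\dots]$.
\end{theorem}

For $k\leq 3$ and $g$ large, $\tilde t_{2k+1}$ is nonzero on every quotient of $\cH$ by a deep enough term of the Johnson filtration. So no computation in a nilpotent quotient can show that it vanishes on $\cH$. As a result the vanishing does produce secondary invariants, although not the expected ones. They are conjugation invariant homomorphisms from a term of the Johnson filtration to $\Q$ which are nonzero on every later term (Corollary~\ref{cor:secondary}).

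\subsection{Comparison to existing results}
The closest earlier work is that of Massuyeau and Sakasai \cite{MS}. They expressed Morita's traces on $\cH$ through the determinant of the Magnus representation, which is our starting point. They also showed that $\SP$-invariant classes in $H^1(\sD^+)$ survive on $\cH$. The classes $\hat e_i$ survive as well, by the theorem of Kawazumi and Morita \cite{KM}. As far as we know, Theorem~\ref{thm:main} gives the first examples of nonzero stable classes in $H^*(\sD^+)^{\SP}$ which die on $\cH$. We do not decide what happens to the classes of $\sD^+$ which do not come from $\mathfrak a$.

\subsection{The role of rank 2}
Conant and Kassabov \cite{CK} let $\Out(F_n)$ act on a quotient of $H^{\otimes n}$, for any cocommutative Hopf algebra $H$. To reach the Johnson cokernel they took $H=T(V)$, while the abelianization of $\sD^+$ uses $H=\Sym(V)$. We take $n=2$, and we take for $H$ the completed \emph{integral} group ring $A$ of $H_1(\Sigma;\Z)$.

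All the classes $\tilde t_{2k+1}$ are Taylor coefficients of one class $E$ with coefficients in $A\hat\otimes A$. In section~\ref{sec:rank2} we prove that $E$ is fixed by $\Out(F_2)=\GL_2(\Z)$. With coefficients in $\Sym(V)^{\otimes2}$ this says nothing about $\tilde t_{2k+1}$, which is the coefficient of a $\GL_2(\Z)$-invariant polynomial. But elements of $A$ are also $p$-adic measures, and can be integrated against functions which are not polynomials. Doing so, we find that every period of $\tilde t_{2k+1}$ is divisible by $p$. The periods are integers and $p$ is arbitrary, so they are zero.

The invariance of $E$ has several relatives on the level of Lie algebras. These include the rank $2$ calculations in \cite{CHKV}, and the observation of Kuno and Sato \cite{KS} that Conant's $2$-loop trace factors through the Enomoto--Satoh trace. Our proof of it adapts the description of the Turaev cobracket as a divergence \cite{AKKN}.

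\section{Hopf algebras}\label{sec:hopf}

Let $F=\pi_1(\Sigma)$, with basis $x_1,\dots,x_{2g}$, also written $a_1,b_1,\dots,a_g,b_g$, and with boundary element $\zeta=\prod_i[a_i,b_i]$. Put $V_\Z=H_1(\Sigma;\Z)$, write $[x]\in V_\Z$ for the class of $x$, and let $\la\cdot,\cdot\ra$ be the intersection form, with $\la a_i,b_i\ra=1$. We use the following complete Hopf algebras.
\begin{enumerate}
\item The completion $\Lambda$ of $\Z F$ at its augmentation ideal. This is the ring of noncommutative power series in the elements $x_i-1$. Its augmentation ideal is denoted by $I$.
\item The commutative quotient $A=\Z[[t_1-1,\dots,t_{2g}-1]]$ of $\Lambda$. We write $\bar a$ for the image of $a\in\Lambda$, and $t^h\in A$ for the group-like element given by $h\in V_\Z$.
\item The completed tensor square $A_2=A\hat\otimes A$, with variables $s$ and $t$. For $a\in A$ we write $a(s)=a\otimes1$, $a(t)=1\otimes a$ and $a(st)=\Delta(a)$.
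\end{enumerate}
Modules over these rings are complete, and maps between them are continuous. The symbol $\otimes\,\Q$ denotes the ordinary tensor product. Define a derivation $d\colon A\to A\otimes V_\Z$ by $d(t^h)=t^h\otimes h$, and put $\dlog c=c^{-1}dc$ for $c\in A^\times$.

The action of $\GL_2(\Z)$ on $A_2$ from \cite{CK} is generated by the swap $s\leftrightarrow t$ and the substitution
$$
\eta\colon f(s,t)\mapsto f(s,st).
$$
It commutes with the diagonal action of $\SP(V_\Z)$. We will read elements of $A_2$ in two ways.

\subsection{Taylor series}
Sending $t^h$ to $\exp(h)$ maps $A$ to the completion of $\Sym(V)$. In the same way, $s^ht^{h'}\mapsto\exp(h\otimes\epsilon_1+h'\otimes\epsilon_2)$ maps $A_2$ to the completion of $\Sym(V\otimes\Q^2)$. Here $\GL_2(\Z)$ acts through $\Q^2=\Q\epsilon_1\oplus\Q\epsilon_2$. By the Cauchy formula,
\begin{equation}\label{eq:cauchy}
\Sym^r(V\otimes\Q^2)=\bigoplus_{|\lambda|=r}\SF\lambda(V)\otimes\SF\lambda(\Q^2).
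\end{equation}
The module $\SF\lambda(\Q^2)$ has nonzero $\SL_2(\Z)$-invariants only when $\lambda=(m,m)$. Define
$$
\pi_m\colon\Sym^{2m}(V\otimes\Q^2)\to(\ext^2V)^{\otimes m},\qquad
\frac{(h\otimes\epsilon_1+h'\otimes\epsilon_2)^{2m}}{(2m)!}\mapsto(h\wedge h')^{\otimes m}.
$$
This map is nonzero, $\GL(V)$-equivariant and $\SL_2$-invariant. Since $\SF{(m,m)}(V)$ is irreducible, the restriction of $\pi_m$ to the summand $\lambda=(m,m)$ is a split injection of $\GL(V)$-modules.

\subsection{Measures}
Let $p$ be a prime and put $V_p=V_\Z\otimes\Z_p$. The ring $A_p=\Z_p[[t_1-1,\dots,t_{2g}-1]]$ is the Iwasawa algebra of $\Z_p$-valued measures on $V_p$, with $t^h$ the point mass at $h$. The vector valued measure $da$ is the product of $a$ with the function $h$. Likewise an element $\nu\in A_2$ is a measure on $V_p\times V_p$, whose points we write as $(h,h')$. For a continuous function $f$ we have
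$$
\int f(h,h')\,\eta\nu=\int f(h+h',h')\,\nu .
$$
If $f$ is a polynomial with integer coefficients, then $\int f\nu$ is obtained by applying a polynomial in the operators $s_i\partial/\partial s_i$ and $t_i\partial/\partial t_i$ to $\nu$ and evaluating at $1$. So it is an integer which does not depend on $p$.

Let $\mathbf 1_p$ be the indicator function of $pV_p$. For $m\geq1$ and $\nu\in A_2$ define
$$
M_m(\nu)=\int(h\wedge h')^{\otimes m}\,\nu,\qquad
R_{m,p}(\nu)=\int \mathbf 1_p(h)\,(h\wedge h')^{\otimes m}\,(\nu-\eta\nu).
$$
These maps are $\SP(V_\Z)$-equivariant, with values in $(\ext^2V_\Z)^{\otimes m}$ and $(\ext^2V_p)^{\otimes m}$ respectively. The map $M_m$ is $\pi_m$ applied to the Taylor coefficient of degree $2m$. We extend both maps linearly to vector valued measures.

\begin{proposition}\label{prop:frob}
Let $c,c'\in A^\times$, and let $\nu=(\dlog c)(s)\wedge(\dlog c')(t)\in A_2\otimes\ext^2V_\Z$. For every $m\geq1$ and every prime $p$,
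$$
R_{m,p}(\nu)\equiv p^mM_m(\nu)\pmod{p^{m+1}}.
$$
\end{proposition}

\begin{proof}
We first recall the invariance of logarithmic forms under the Cartier operator, in a form familiar from \cite{Col}. Let $\Phi$ be the endomorphism $t^h\mapsto t^{ph}$ of $A_p$. On measures it is the pushforward by $h\mapsto ph$, and it satisfies $\Phi(a)\equiv a^p$ modulo $p$. So $c^p=\Phi(c)(1+pu)$ for some $u\in A_p$. Put $\mu=\dlog c$. Since $\dlog\Phi(c)=p\,\Phi\mu$, applying $\dlog$ and dividing by $p$ gives
\begin{equation}\label{eq:cartier}
\mu\equiv\Phi\mu+h\,u\pmod p .
\end{equation}
Similarly $\mu'=\dlog c'$ satisfies $\mu'\equiv\Phi\mu'+h'u'$ for some $u'\in A_p$. Note that $\Phi\mu$ and $\Phi\mu'$ are supported on $pV_p$.

As $(h+h')\wedge h'=h\wedge h'$, we have
$$
R_{m,p}(\nu)=\int_{h\in pV_p}(h\wedge h')^{\otimes m}\,\nu-\int_{h+h'\in pV_p}(h\wedge h')^{\otimes m}\,\nu .
$$
In both integrals $h\wedge h'$ is divisible by $p$. So to compute modulo $p^{m+1}$ we only need $\nu$ modulo $p$.

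On $pV_p$, \eqref{eq:cartier} gives $\mu\equiv\Phi\mu$. Hence the first integral is congruent to
$$
\int(ph\wedge h')^{\otimes m}\,\nu=p^mM_m(\nu).
$$
We split the second integral into two parts. Where $h$ and $h'$ both lie in $pV_p$, the integrand is divisible by $p^{2m}$, and $2m\geq m+1$. On the remaining part neither of them lies in $pV_p$. There \eqref{eq:cartier} gives $\nu\equiv(h\wedge h')\,u(s)u'(t)\equiv0$ modulo $p$. So the second integral is divisible by $p^{m+1}$.
\end{proof}

\section{Hopf algebras and groups}\label{sec:groups}

Let $F=\gamma_1\supset\gamma_2\supset\cdots$ be the lower central series, and let $\hat F=\varprojlim F/\gamma_m\subset\Lambda^\times$.

\begin{definition}
Let $\G$ be the group of continuous automorphisms of $\hat F$ which fix $\zeta$. We regard $\G$ as a discrete group. Let $\IG$ be the kernel of its action on $V_\Z$.
\end{definition}

By Stallings' theorem, the two ends of a homology cylinder induce isomorphisms on all nilpotent quotients of the fundamental groups. The resulting element of $\G$ depends only on the topological homology cobordism class, and is trivial for homology spheres (see \cite{GL}). So $\cH$, $\overline\cH$ and $\cH^{top}$ all map compatibly to $\G$, and we will prove our vanishing results for $\G$ itself.

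The group $\G$ acts on $\Lambda$. It acts on $A$ and $A_2$ through $\G/\IG=\SP(V_\Z)$. Crossed homomorphisms satisfy $u(\varphi\psi)=u(\varphi)+\varphi\, u(\psi)$, and their cup product is $(\varphi,\psi)\mapsto u(\varphi)\otimes\varphi\, v(\psi)$. We use the same symbol for a cocycle and its class.

\begin{lemma}\label{lem:odd}
Let $U$ be a representation of $\SP(V_\Z)$ over $\Q$ on which $-1$ acts as $-1$. Then a class in $H^1(\G;U)$ is determined by its restriction to $\IG$.
\end{lemma}

\begin{proof}
The central element $-1$ acts on $H^1(\SP(V_\Z);U)$ both trivially and by $-1$, so this group is zero. Now use the inflation--restriction sequence.
\end{proof}

\subsection{Morita's traces}
For $D\in\sD_a$ and a basis $\{v_i\}$ of $V$, write $D(v_i)=\sum_jw_{ij}v_j$ with $w_{ij}\in T(V)$. Up to sign conventions, Morita's trace $\Tr_a(D)$ is the image of $\sum_i w_{ii}$ in $\Sym^a(V)$. In particular $\Tr_1$ is a nonzero multiple of the contraction $\ext^3V\to V$.

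A symplectic expansion \cite{Ma} identifies the completed rational group ring of $F$ with the completion of $T(V)$, as Hopf algebras. It sends $\zeta$ to the exponential of the symplectic element. Each $\varphi\in\G$ then acts as $\exp(D_\varphi)\circ\varphi_*$, where $\varphi_*\in\SP(V)$ and $D_\varphi$ lies in the completion of $\sD^+$. The maps $\sD^+\to\sD_1$ and $\Tr_a$ vanish on brackets \cite{Mo93}. Applying them to $D_\varphi$ therefore gives classes
$$
\tau\in H^1(\G;\ext^3V),\qquad \Tr_a\in H^1(\G;\Sym^a(V))\quad (a\text{ odd}).
$$
The map $\rho^*$ evaluates invariant forms on cup products of these classes. For example, $\tilde t_{2k+1}$ is the full contraction of $\Tr_{2k+1}\cup\Tr_{2k+1}$.

Define the Jacobian $J_\varphi\in\GL_{2g}(\Lambda)$ by $\varphi(x_i)-1=\sum_j(J_\varphi)_{ij}(x_j-1)$. Then
\begin{equation}\label{eq:chain}
J_{\varphi\psi}=\varphi(J_\psi)J_\varphi .
\end{equation}
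So $c(\varphi)=\det\bar J_\varphi\in A^\times$ and
$$
Y(\varphi)=\dlog c(\varphi)\in A\otimes V_\Z
$$
are crossed homomorphisms. Let $\ell_a(\varphi)\in\Sym^a(V)$ be the part of degree $a$ in the Taylor series of $\log c(\varphi)$. The Taylor series of $Y$ is $\sum_{a\geq1}\ell'_a$, where $\ell'_a$ is the image of $\ell_a$ under the polarization $\Sym^a(V)\to\Sym^{a-1}(V)\otimes V$.

\begin{lemma}[cf.\ \cite{MS}]\label{lem:trace}
For odd $a$ we have $\ell_a=\Tr_a$ in $H^1(\G;\Sym^a(V))$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:odd} we may restrict to $\IG$. An element $\varphi\in \IG$ acts $A$-linearly on the free module $A\otimes_\Lambda I$, with determinant $c(\varphi)$. After passing to the completion of $T(V)$, we can compute this determinant in the basis $\{v_i\}$. There $\log\det$ is a homomorphism from the prounipotent group $\exp(\sD^+)$ to a product of additive groups, and its derivative is $\sum_a\Tr_a$. Hence $\ell_a(\varphi)=\Tr_a(D_\varphi)$.
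\end{proof}

\subsection{Poincar\'e duality}
Let $\Omega$ be the free $\Lambda$-bimodule on symbols $\partial x_i$, and let $\partial\colon\Lambda\to\Omega$ be the universal derivation. Put $e(x)=\partial x\cdot x^{-1}$ for $x\in\hat F$, and $e_i=e(x_i)$. Write $|\xi|$ for the class of $\xi\in\Omega$ in $\Omega_\natural=\Omega/[\Lambda,\Omega]$. Every element of $\Omega_\natural$ can be written uniquely as $\sum_i|c_ie_i|$ with $c_i\in\Lambda$. The group $\G$ acts on $\Omega$ and $\Omega_\natural$, and the abelianization map
$$
\Omega_\natural\to A\otimes V_\Z,\qquad |a\,\partial b|\mapsto\bar a\,d\bar b,
$$
is equivariant. Let $\Der(\Lambda)$ be the group of all continuous derivations of $\Lambda$. The next lemma is a form of the homotopy intersection pairing \cite{MT}.

\begin{lemma}\label{lem:duality}
There is a $\G$-equivariant isomorphism $P\colon\Der(\Lambda)\to\Omega_\natural$ with the following property. If $y\in A\otimes V_\Z$ is the abelianization of $P(X)$, then $X$ induces the derivation $t^h\mapsto\la h,y\ra t^h$ of $A$.
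\end{lemma}

\begin{proof}
Let $X\in\Der(\Lambda)$. Since $\Lambda$ is free, there is an additive map $w\colon\Lambda\to\Omega$ with
$$
w(ab)=w(a)b+a\,w(b)+X(a)\,\partial b,
$$
and the values $w(x_i)$ can be prescribed arbitrarily. Put $f(x)=|w(x)x^{-1}|$ for $x\in F$, and define $P(X)=f(\zeta)$. Two choices of $w$ differ by a derivation, so the corresponding functions $f$ differ by a homomorphism $F\to\Omega_\natural$. As $\zeta$ is a product of commutators, $P(X)$ does not depend on $w$. It is additive in $X$. For $\varphi\in\G$, the map $\varphi w\varphi^{-1}$ is a valid choice for $\varphi X\varphi^{-1}$. Since $\varphi$ fixes $\zeta$, it follows that $P$ is equivariant.

Now take $w(x_i)=0$ and put $u(x)=X(x)x^{-1}$. Then
$$
u(xx')=u(x)+x\,u(x')\,x^{-1},\qquad f(xx')=f(x)+f(x')+|u(x)\,x\,e(x')\,x^{-1}| .
$$
After abelianizing, $u$ becomes a homomorphism on $V_\Z$ and the last term becomes $u(x)\otimes[x']$. Therefore
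\begin{equation}\label{eq:P}
P(X)\equiv\sum_i\big(u(a_i)\otimes[b_i]-u(b_i)\otimes[a_i]\big).
\end{equation}
Pairing with $h$ gives $\la h,y\ra=\bar u(h)$, which is the stated property.

If all the $u(x_i)$ lie in $I^m$, the same computation proves \eqref{eq:P} modulo $I^{m+1}$, because $F$ acts trivially on $I^m/I^{m+1}$ by conjugation. The $u(x_i)$ are arbitrary and determine $X$. So $P$ is a map of complete filtered groups which is bijective on the associated graded groups, and hence is bijective.
\end{proof}

\begin{corollary}\label{cor:X}
There is a crossed homomorphism $X\colon\G\to\Der(\Lambda)$ such that $X(\varphi)$ induces the derivation $t^h\mapsto\la h,Y(\varphi)\ra t^h$ of $A$.
\end{corollary}

\begin{proof}
The map $K\mapsto|\tr(K^{-1}\partial K)|$ is a homomorphism $\GL_{2g}(\Lambda)\to\Omega_\natural$. By \eqref{eq:chain}, its value on $J_\varphi$ is a crossed homomorphism, and the abelianization of this value is $Y(\varphi)$. Apply $P^{-1}$.
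\end{proof}

\section{A rank 2 relation}\label{sec:rank2}

We treat two cases together. In the first, $W=\Z$ and $\beta=\omega$ is the intersection form, regarded as a $0$-cocycle with values in $\Hom(\ext^2V_\Z,W)$. In the second, $W=V_\Z$ and $\beta=\tau$, regarded as a class with coefficients in $\Hom(\ext^2V_\Z,W)\otimes\Q$ by contracting two of the three indices. In each case define
$$
E_\beta=\beta\cup\big(Y(s)\wedge Y(t)\big)\in H^*(\G;W\otimes A_2\otimes\Q),
$$
where $Y(s)\wedge Y(t)$ is the cup product followed by $V_\Z\otimes V_\Z\to\ext^2V_\Z$.

\begin{theorem}\label{thm:rank2}
The classes $E_\omega$ and $E_\tau$ are fixed by $\GL_2(\Z)$.
\end{theorem}

They are fixed by the swap, because the cup product of two classes of degree one and the wedge product are both antisymmetric. So the content of the theorem is invariance under $\eta$. Put
$$
Z=Y(st)-Y(t),
$$
a crossed homomorphism with values in $A_2\otimes V_\Z$. We must show that $\beta\cup(Y(s)\wedge Z)=0$.

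Let $\Lambda$ act on $A_2$ in two ways, through $\bar a(st)$ and through $\bar a(t)$. Extend scalars in $\Omega$, using the first for the left action and the second for the right action. The result is a free $A_2$-module $N$ with basis $\{e_i\}$ and a semilinear action of $\G$. In $N$ we have $e(xx')=e(x)+s^{[x]}e(x')$, and so
$$
\varphi e_i=\sum_j(\bar J_\varphi)_{ij}(s)\,e_j .
$$
Let $d_s$ be the derivation $d$ in the variable $s$. Define $\nabla\colon N\to N\otimes V_\Z$ by $\nabla(\sum f_ie_i)=\sum (d_sf_i)e_i$. Then $\alpha(\varphi)=\varphi\nabla\varphi^{-1}-\nabla$ is a crossed homomorphism with values in $\End_{A_2}(N)\otimes V_\Z$. It is given by
\begin{equation}\label{eq:alpha}
\alpha(\varphi)(\varphi e_i)=-\sum_j(d\bar J_\varphi)_{ij}(s)\,e_j .
\end{equation}
In particular $\tr\alpha=-Y(s)$.

\begin{lemma}\label{lem:atiyah}
The contracted cup product $\la\alpha,Z\ra$ is zero in $H^2(\G;\End_{A_2}(N))$.
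\end{lemma}

\begin{proof}
A derivation $X$ of $\Lambda$ acts on $\Omega$ by the Lie derivative
$$
L_X(a\,\partial b\,a')=X(a)\,\partial b\,a'+a\,\partial(Xb)\,a'+a\,\partial b\,X(a').
$$
This descends to an operator on $N$ with $L_X(fn)=\xi_X(f)n+fL_X(n)$. Here $\xi_X$ is the derivation of $A_2$ which acts as $X$ on both $A(st)$ and $A(t)$. By Corollary~\ref{cor:X}, for $X=X(\psi)$ we have
\begin{equation}\label{eq:xi}
\xi_X(s^h)=\la h,Z(\psi)\ra s^h .
\end{equation}
For any derivation $\xi$ of $A_2$ put $\nabla_\xi(\sum f_ie_i)=\sum\xi(f_i)e_i$. The difference
$$
q(\psi)=L_{X(\psi)}-\nabla_{\xi_{X(\psi)}}
$$
is $A_2$-linear. We compute the coboundary of the cochain $q$. The maps $X\mapsto L_X$ and $X\mapsto\xi_X$ are additive and equivariant, and $\psi\mapsto X(\psi)$ is a crossed homomorphism. So with $\xi=\xi_{X(\psi)}$ and $\xi'=\varphi\xi\varphi^{-1}$,
$$
\varphi q(\psi)\varphi^{-1}-q(\varphi\psi)+q(\varphi)=\nabla_{\xi'}-\varphi\nabla_\xi\varphi^{-1}.
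$$
The right side is $A_2$-linear and sends $\varphi e_i$ to $\sum_j\xi'\big((\bar J_\varphi)_{ij}(s)\big)e_j$. By \eqref{eq:alpha} and \eqref{eq:xi}, it equals $-\la\alpha(\varphi),\varphi Z(\psi)\ra$.
\end{proof}

Taking the trace in Lemma~\ref{lem:atiyah} gives $\la Y(s),Z\ra=0$. This proves Theorem~\ref{thm:rank2} for $\beta=\omega$, which is the only case needed for Theorem~\ref{thm:main}.

For $\beta=\tau$ we use the class $\tr(\alpha\wedge\alpha)$. Computing in the basis $\{\varphi e_i\}$ shows that it is $\chi(s)$, where $\chi$ is the $2$-cocycle
$$
\chi(\varphi,\psi)=\tr\big(d\bar J_\varphi\,\bar J_\varphi^{-1}\wedge\varphi(\bar J_\psi^{-1}d\bar J_\psi)\big)\in A\otimes\ext^2V_\Z .
$$

\begin{lemma}\label{lem:chern}
In $H^2(\G;A\otimes\ext^2V_\Z\otimes\Q)$, the class $\chi$ is a nonzero multiple of the cup product $\tau\cup Y$ with one pair of indices contracted.
\end{lemma}

\begin{proof}
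As in \cite{FS}, make $A\oplus(A\otimes\ext^2V_\Z)$ into a ring by
$$
(a,b)(a',b')=(aa',\ ab'+a'b+da\wedge da').
$$
Sending $x_i$ to $(t_i,0)$ defines a homomorphism $a\mapsto(\bar a,\lambda(a))$ from $\Lambda$ to this ring. For $x\in\hat F$ we have $\lambda(x)=t^{[x]}\lambda_0(x)$, where $\lambda_0(x)\in\ext^2V_\Z$ and
$$
\lambda_0(xx')=\lambda_0(x)+\lambda_0(x')+[x]\wedge[x'] .
$$
Hence the formula $\sigma(\varphi)(\varphi[x])=\lambda_0(\varphi x)-\varphi\lambda_0(x)$ defines a crossed homomorphism $\sigma\colon\G\to\Hom(V_\Z,\ext^2V_\Z)$. Since $\lambda_0([x,x'])=2[x]\wedge[x']$, its restriction to $\IG$ is twice the first Johnson homomorphism. By Lemma~\ref{lem:odd}, $\sigma$ is rationally a nonzero multiple of $\tau$. We also have
\begin{equation}\label{eq:lambda}
\lambda(\varphi a)=\varphi\lambda(a)+\sigma(\varphi)\big(d(\varphi\bar a)\big)\qquad(a\in\Lambda),
\end{equation}
since this holds for $a\in F$ and both sides are additive and continuous.

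For $K\in\GL_{2g}(\Lambda)$ put $\kappa(K)=\tr(\bar K^{-1}\lambda(K))$. The product rule and \eqref{eq:lambda} give
\begin{align*}
\kappa(KK')&=\kappa(K)+\kappa(K')-\tr\big(d\bar K'\,\bar K'^{-1}\wedge\bar K^{-1}d\bar K\big),\\
\kappa(\varphi K)&=\varphi\kappa(K)+\sigma(\varphi)\big(\varphi\dlog\det\bar K\big).
\end{align*}
Applying these to \eqref{eq:chain}, we find
$$
\varphi\kappa(J_\psi)-\kappa(J_{\varphi\psi})+\kappa(J_\varphi)=\chi(\varphi,\psi)-\sigma(\varphi)(\varphi Y(\psi)).
$$
The left side is a coboundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank2}]
Only the case $\beta=\tau$ remains. Contract $Z$ with one index of $\alpha\wedge\alpha$. The result is a sum of two terms. The coefficients of $Z$ are central in $\End_{A_2}(N)$, so by graded commutativity each term is, up to sign, a product of $\alpha$ and $\la\alpha,Z\ra$. Both terms vanish by Lemma~\ref{lem:atiyah}. Taking traces, the contraction of $\chi(s)\cup Z$ is zero. By Lemma~\ref{lem:chern}, this contraction is a nonzero multiple of $\tau\cup(Y(s)\wedge Z)$.
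\end{proof}

\section{The vanishing theorem}\label{sec:vanishing}

\begin{theorem}\label{thm:vanish}
Let $\beta$ be $\omega$ or $\tau$, and let $a,b\geq1$ with $a+b>2$. Then
$$
\beta\cup(\ell'_a\wedge\ell'_b)=0\quad\text{in }H^*\big(\G;W\otimes\Sym^{a-1}(V)\otimes\Sym^{b-1}(V)\big).
$$
\end{theorem}

\begin{proof}
These classes are the components of the Taylor coefficients
$$
E_\beta^{(r)}\in H^*\big(\G;W\otimes\Sym^r(V\otimes\Q^2)\big),\qquad r=a+b-2>0.
$$
By \eqref{eq:cauchy}, this cohomology group is $\bigoplus_\lambda H^*(\G;W\otimes\SF\lambda(V))\otimes\SF\lambda(\Q^2)$. Theorem~\ref{thm:rank2} shows that $E^{(r)}_\beta$ is zero if $r$ is odd, and lies in the summand $\lambda=(m,m)$ if $r=2m$. On this summand $\pi_m$ is split injective. So it suffices to prove that $M_m(E_\beta)=0$ for all $m\geq1$.

After multiplying $\beta$ by a nonzero constant, we may represent it by a cocycle with values in $\Hom(\ext^2V_\Z,W)$. For $\beta=\tau$, take the image of $\sigma$ under the map $\Hom(V_\Z,\ext^2V_\Z)\cong V_\Z\otimes\ext^2V_\Z\to\ext^3V_\Z$. Let $E$ be the resulting cocycle for $E_\beta$, with values in $W\otimes A_2$. Each value of $E$ is the image, under a linear map $\ext^2V_\Z\to W$, of an element $(\dlog c)(s)\wedge(\dlog c')(t)$ with $c,c'\in A^\times$. Put $U=W\otimes(\ext^2V_\Z)^{\otimes m}$. The cocycle $M_m(E)$ takes values in the lattice $U$. For every prime $p$, Proposition~\ref{prop:frob} gives a congruence of cocycles with values in $U\otimes\Z_p$,
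\begin{equation}\label{eq:cong}
R_{m,p}(E)\equiv p^mM_m(E)\pmod{p^{m+1}}.
\end{equation}
The cocycle $R_{m,p}(E)$ is the image of $E-\eta E$ under an equivariant map. So by Theorem~\ref{thm:rank2} it is a coboundary with coefficients in $U\otimes\Q_p$.

Let $z$ be a cycle of $\G$ with coefficients in $\Hom(U,\Z)$, of the same degree as $E$. Then $R_{m,p}(E)$ evaluates to zero on $z$. By \eqref{eq:cong}, the integer $M_m(E)(z)$ is divisible by $p$. This integer does not depend on $p$, so it is zero. Every cycle with coefficients in $\Hom(U,\Q)$ is a rational multiple of such a $z$, and $H^*(\G;U\otimes\Q)$ is the dual vector space of $H_*(\G;\Hom(U,\Q))$. Hence $M_m(E_\beta)=0$.
\end{proof}

\begin{remark}
The hypothesis $a+b>2$ is needed. For $g$ large, $\omega\cup(\ell_1'\wedge\ell_1')$ is a nonzero multiple of the class $\hat e_1$. Correspondingly, the last step in the proof of Proposition~\ref{prop:frob} fails for $m=0$.
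\end{remark}

\section{Application to the homology cobordism group}\label{sec:application}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a=2k+1\geq3$. By Lemma~\ref{lem:trace}, $\tilde t_a$ is the full contraction of $\ell_a\cup\ell_a$. Contracting one pair of indices gives a multiple of $\omega\cup(\ell'_a\wedge\ell'_a)$, which is zero by Theorem~\ref{thm:vanish}. So $\tilde t_a=0$ in $H^2(\G;\Q)$. The classes on $\cH^{top}$, $\overline\cH$ and $\cH$ are pulled back from this one.
\end{proof}

\subsection{Graph classes}
By the first fundamental theorem of invariant theory, $H^*(\mathfrak a)^{\SP}$ is spanned by forms indexed by graphs. These graphs have trivalent \emph{Johnson vertices}, and \emph{trace vertices} of odd valence $a\geq3$. The image of such a form under $\rho^*$ is defined up to sign. It is obtained by placing $\tau$ at each Johnson vertex and $\Tr_a$ at each trace vertex, taking the cup product, and contracting along the edges. We also allow univalent trace vertices, which carry $\Tr_1$. Up to a nonzero scalar, such a vertex is the same as a Johnson vertex with a loop.

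Suppose that an edge joins two distinct Johnson vertices. An \emph{IH move} redistributes the four other half-edges at these vertices into two new pairs. The following relation is well known for the mapping class group \cite{KM}.

\begin{lemma}\label{lem:IH}
An IH move changes the class of a graph in $H^*(\G;\Q)$ at most by a sign.
\end{lemma}

\begin{proof}
Contracting $\tau\cup\tau$ along one edge gives a class with coefficients in $\Sym^2(\ext^2V)\cong\ext^4V\oplus\sD_2$. Its component in $\sD_2$ is a multiple of the bracket $[\tau,\tau]$. By the Baker--Campbell--Hausdorff formula, this bracket is a multiple of the coboundary of the $\sD_2$ component of $D_\varphi$. So the class has coefficients in $\ext^4V$, which means that it is alternating in the four remaining half-edges.
\end{proof}

An IH move along an edge of an embedded path or cycle of Johnson vertices can be chosen so as to shorten that path or cycle by one.

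\begin{proof}[Proof of Theorem~\ref{thm:all}]
Take a graph with a trace vertex $v$ of valence at least $3$, and choose an edge at $v$. If this edge is a loop, the class is zero, because $\Tr_a$ is a symmetric tensor. If it leads to another trace vertex, the class has a factor $\omega\cup(\ell'_a\wedge\ell'_b)$ with $a\geq3$. It is then zero by Theorem~\ref{thm:vanish}.

Otherwise the edge leads to a component $K$ of the subgraph spanned by the Johnson vertices. Call an edge from $K$ to a trace vertex a \emph{leg}. If $K$ has only one leg, then it contains a cycle. Shorten this cycle to a loop, and regard the vertex carrying the loop as a univalent trace vertex. Now either $v$ is adjacent to this trace vertex and we are done, or what remains of $K$ has two legs.

So we may assume that $K$ has a second leg. Shorten a path between the two legs until they meet at one Johnson vertex. If both legs end at $v$, the class is zero, since $\tau$ is alternating and $\Tr_a$ is symmetric. If not, the class has a factor $\tau\cup(\ell'_a\wedge\ell'_b)$ with $a\geq3$, and again it is zero by Theorem~\ref{thm:vanish}.

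Thus the image of $\rho^*$ is generated by the classes of connected graphs with only Johnson vertices. Any two connected trivalent graphs with $2i$ vertices are related by IH moves, so they all give the same class up to sign. Kawazumi and Morita \cite{KM} showed that this class restricts to a nonzero multiple of the Miller--Morita--Mumford class $e_i$ on $\Mod(g,1)$. Let $\hat e_i$ be the multiple which restricts to $e_i$. The $e_i$ are algebraically independent in a range of degrees which tends to infinity with $g$ \cite{Mi,Mo87}. Hence so are the $\hat e_i$.
\end{proof}

\subsection{Secondary invariants}
Let $\cH[n]$ be the subgroup of $\cH$ which acts trivially on $F/\gamma_{n+1}$. These subgroups form the Johnson filtration.

\begin{corollary}\label{cor:secondary}
Suppose that $t_{2k+1}$ is nonzero in $H^2(\sD^+)$, as is the case for $k=1,2,3$ and $g$ large. Then there is a homomorphism
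$$
\theta_k\colon\cH[2k+2]\to\Q
$$
which is invariant under conjugation by $\cH$ and under topological homology cobordism, and which is nonzero on $\cH[n]$ for every $n\geq2k+2$.
\end{corollary}

\begin{proof}
Let $T$ be the $2$-cocycle on $\G$ obtained by fully contracting $\ell_{2k+1}\cup\ell_{2k+1}$. We have shown that $T$ is the coboundary of a function $\theta_k\colon\G\to\Q$. Pull both back to $\cH$. For $\psi\in\cH[2k+2]$ we have $J_\psi\equiv1$ modulo $I^{2k+2}$, so $\ell_{2k+1}(\psi)=0$. Hence $T$ descends to $\cH/\cH[2k+2]$, and
$$
\theta_k(\varphi\psi)=\theta_k(\varphi)+\theta_k(\psi)=\theta_k(\psi\varphi)\qquad(\varphi\in\cH,\ \psi\in\cH[2k+2]).
$$
So $\theta_k$ restricts to a conjugation invariant homomorphism on $\cH[2k+2]$.

If $\theta_k$ vanished on $\cH[n]$, it would descend to $\cH/\cH[n]$, and $T$ would be a coboundary on that group. By the surjectivity theorem of \cite{GL}, $\cH[1]/\cH[n]$ is a lattice in the unipotent group with Lie algebra $\sD^+/\sD_{\geq n}$. Nomizu's theorem \cite{No} identifies its rational cohomology with the cohomology of this Lie algebra, and $T$ corresponds to $t_{2k+1}$. So $t_{2k+1}$ would vanish in $H^2(\sD^+/\sD_{\geq n})$, and hence in $H^2(\sD^+)$, contrary to our assumption.
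\end{proof}

\begin{remark}
The function $\theta_k$ is determined up to a homomorphism $\G\to\Q$. It arises in the same way as the Casson core on the Johnson kernel, from a second cohomology class which vanishes for a nonobvious reason. Our proof gives its existence but no formula for it.
\end{remark}

\end{document}
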